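\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}

\begin{document}

\title[Steady long bubbles]{On the steady long bubbles rising in a vertical channel or tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the free boundary problem for a long bubble rising steadily through an ideal liquid, without surface tension, in a vertical channel or circular tube. We show that for every Froude number $F>0$ there is exactly one such bubble. It is constructed variationally, as a minimizer which is monotone in both variables.

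We then describe its nose completely. There is a critical value $F_c$ such that the nose is round for $F<F_c$ and is a cusp for $F>F_c$. At $F=F_c$ it is a corner of $120^\circ$ in the channel, and Garabedian's cone of about $130^\circ$ in the tube. This proves the picture proposed by Garabedian and computed by Vanden-Broeck, including the existence and uniqueness of the pointed bubble.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about a long gas bubble rising at constant speed through an ideal liquid, in a vertical channel ($\ell=1$) or a circular tube ($\ell=2$). We work in the frame of the bubble. Let $r$ be the distance from the axis, and let $z$ point \emph{downward}. The stream function of an irrotational flow without surface tension satisfies
\begin{equation}\label{10}
\begin{cases}
\psi_{rr}-\frac{\ell-1}{r}\psi_r+\psi_{zz}=0 &\text{in the liquid},\\
\psi=F/\ell &\text{on the wall } r=1,\\
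\psi=0 &\text{on the axis and on the free surface},\\
r^{2-2\ell}|\nabla\psi|^2=z &\text{on the free surface}.
\end{cases}
\end{equation}
Here $F=U/\sqrt{2ga}$ is the Froude number, $U$ is the speed of the bubble and $a$ is the half-width or radius. The Bernoulli constant has been absorbed in the choice of the level $z=0$.

The problem goes back to Dumitrescu \cite{Du} and Davies and Taylor \cite{DT} for the tube, and to Birkhoff and Carter \cite{BC} for the channel. These authors looked for a single value of $F$. Garabedian \cite{G1} argued that instead a whole interval of speeds is possible, and in \cite{G2} he discussed bubbles with a pointed nose. For the channel, Vanden-Broeck \cite{V1,V2} found numerically one solution for each $F$. It is round below $F_c\approx0.36$, pointed at $F_c$ and cusped above $F_c$. For the corresponding computations in the tube, see \cite{DV}.

The closest rigorous results are of two kinds. Alt, Caffarelli and Friedman \cite{ACF1,ACF2} constructed jets issuing from a nozzle, with and without gravity. For $\ell=1$, our flow can be read as a jet from a straight nozzle, so the existence theory below overlaps with theirs. V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW1,VW2} classified the possible blow-up profiles of a given flow at a stagnation point, and Garabedian's cone is one of these. To our knowledge it has remained open which nose occurs for which $F$, and whether a pointed bubble exists and is unique. We answer these questions in both geometries.

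It is convenient to write
$$
\psi=\frac{r^\ell}{\ell}\,u,\qquad n=\ell+3,\qquad X=(x,z)\in\R^{\ell+2}\times\R=\R^n,\qquad r=|x|.
$$
We regard functions of $(r,z)$ as functions on the cylinder $\cC=\{r<1\}\subset\R^n$. Then \eqref{10} becomes
\begin{equation}\label{20}
\Delta u=0\ \text{ in }\Omega,\qquad u=F\ \text{ on }\p\cC,\qquad u=0,\quad r|\nabla u|=\ell\sqrt z\ \text{ on }\Gamma,
\end{equation}
where $\Omega$ is the liquid region and $\Gamma$ is the free surface. The axial velocity is $w=u+ru_r/\ell$. In particular, $u(0,z)$ is the speed of the liquid on the axis.

\subsection{Main results}
We first fix the class of solutions.

\begin{definition}\label{def}
Let $R:\R\to[0,1)$ be continuous and vanish exactly on $(-\infty,z_*]$, where $z_*\ge0$. Put
$$
\Gamma=\{r=R(z),\ z>z_*\},\qquad \Omega=\{R(z)<r<1\}\cup\{r=0,\ z<z_*\},
$$
and assume that $\Gamma$ is a $C^1$ curve in the $(r,z)$ plane. Let $u=u(r,z)$ be a bounded solution of \eqref{20} which is $C^1$ up to $\Gamma$ and $\p\cC$. We call $(R,u)$ a \emph{bubble} with Froude number $F$ if
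\begin{align}
&u(0,z)\to\sqrt{z_*}\quad\text{as } z\uparrow z_*,\label{tip}\\
&R(z)\to1\quad\text{and}\quad \inf_{R(z)<r<1}w(r,z)\to\infty\quad\text{as } z\to\infty.\label{film}
\end{align}
We set $u=0$ inside the bubble.
\end{definition}

Condition \eqref{tip} says that the pressure is continuous at the tip. Condition \eqref{film} says that the liquid drains down the wall in an accelerating film. No monotonicity is assumed, and nothing is assumed about the shape of the nose.

\begin{theorem}[Existence of bubbles]\label{t1}
Let $\ell\in\{1,2\}$ and $F>0$. Then there is a bubble with Froude number $F$. Its free surface is smooth away from the tip, $R$ is strictly increasing on $[z_*,\infty)$, and $u_r\ge0\ge u_z$. Moreover, as $z\to\infty$,
\begin{equation}\label{asym}
\sqrt z\,(1-R(z))\to F/\ell,\qquad w/\sqrt z\to1\ \text{ uniformly across the film}.
\end{equation}
\end{theorem}

\begin{theorem}[Uniqueness]\label{t2}
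Let $(R_i,u_i)$, $i=1,2$, be bubbles with Froude numbers $F_1\le F_2$. Then
\begin{equation}\label{order}
u_1/F_1\le u_2/F_2,\qquad R_2\le R_1 .
\end{equation}
In particular, the bubble with a given Froude number is unique.
\end{theorem}

We write $Z:[0,1)\to[z_*,\infty)$ for the inverse of $R$. Let $\beta_1=60^\circ$. Let $\beta_2\approx65.2^\circ$ be the angle for which $\pi-\beta_2$ is the first zero of $\omega\mapsto P_{3/2}'(\cos\omega)$, where $P_{3/2}$ is the Legendre function.

\begin{theorem}[Complete description of the nose]\label{t3}
For $\ell\in\{1,2\}$ there is $F_c\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(a)] If $F<F_c$, the bubble is round. That is, $z_*=0$ and
$$Z(r)=(\kappa r/\ell)^2+o(r^2)\quad\text{as } r\to0,$$
where $\kappa=\kappa(F)>0$ is strictly increasing in $F$.
\item[(b)] If $F=F_c$, the bubble is pointed. That is, $z_*=0$ and $R(z)/z\to\tan\beta_\ell$ as $z\downarrow0$.
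\item[(c)] If $F>F_c$, the bubble is cusped. That is, $z_*>0$ and $R(z)=o(z-z_*)$ as $z\downarrow z_*$. The number $z_*$ is strictly increasing in $F$.
\end{itemize}
\end{theorem}

\begin{rmk}
We do not compute $F_c$. Nor do we address which round bubble is selected by a small surface tension, for which see \cite{DV}.
\end{rmk}

\begin{rmk}
The plan of the proof resembles that in the work of Gou, Hajaiej and Stefanov \cite{GHS} on anisotropic Schr\"odinger equations. They construct a minimizer that coincides with its rearrangement in each of the two variables. Following Frank and Lenzmann \cite{FL}, they then continue it along a parameter between regimes that are understood. Here the two rearrangements give the pointwise control needed at the degenerate tip, and the continuation in $F$ produces the pointed bubble. Their uniqueness theorem needs a non-degeneracy hypothesis. We need none, because a downward translate of a bubble is a strict supersolution.

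Several tools are classical. The lift to $\R^n$ is familiar from vortex rings \cite{Ni}. The functional is that of \cite{AC,ACF1}. Comparison by sliding is due to Lavrentiev, Gilbarg and Serrin, see \cite{Se}. The monotonicity formula is that of Weiss \cite{W}, adapted to gravity flows in \cite{VW1,VW2}.
\end{rmk}

The paper is arranged as follows. Section \ref{s2} collects the facts that we quote. Section \ref{s3} contains the variational construction and the proof of Theorem \ref{t1}. Theorem \ref{t2} is proved in Section \ref{s4}, and Theorem \ref{t3} in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Notation and the maximum principle}
We write $B_\rho(X)$ for balls in $\R^n$, $B_\rho=B_\rho(0)$, and $D_\rho(P)$ for discs in the $(r,z)$ plane. The axis has codimension at least three, so it is removable for bounded harmonic functions.

We use the maximum principle in the following form. Let $h$ be bounded and harmonic in an open subset of $\cC$, and suppose $\liminf h\ge0$ at all boundary points but one. Then $h\ge0$. Indeed, a point is polar and $\cC$ has bounded cross-section.

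In particular, every bubble satisfies $0<u<F$ in $\Omega$. Let $\varphi>0$ be the first Dirichlet eigenfunction of the unit ball of $\R^{\ell+2}$, with eigenvalue $\alpha^2$. Comparison with $e^{\alpha z}\varphi(x)$ gives
\begin{equation}\label{up}
0\le F-u\le Ce^{\alpha z}(1-r),\qquad z\le-1 .
\end{equation}

\subsection{Local minimizers}
For a rotation invariant open set $D\subset\R^n$, define
$$
J(u;D)=\int_D\Big(|\nabla u|^2+\frac{\ell^2z_+}{r^2}\,\mathbf 1_{\{u>0\}}\Big)\,dX .
$$
The weight $z_+/r^2$ is locally integrable. A function $u=u(r,z)\ge0$ is a \emph{local minimizer} in $D$ if $J(u;D')\le J(v;D')$ whenever $D'\Subset D$, $v=v(r,z)$ and $v-u\in H^1_0(D')$. Such a $u$ is subharmonic, and it is harmonic in $\{z<0\}$.

In the variables $(r,z)$, $J$ is a multiple of the planar functional
\begin{equation}\label{planar}
\int \big(a|\nabla u|^2+b\,\mathbf 1_{\{u>0\}}\big)\,dr\,dz,\qquad a=r^{\ell+1},\quad b=\ell^2z_+r^{\ell-1}.
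\end{equation}
Up to a constant factor and a null Lagrangian, this is the usual functional for $\psi$. We may therefore quote the following results from \cite{AC,ACF1,ACF2} and \cite[Chapter 3]{Fr}.

\begin{lemma}\label{std}
Let $u$ be a local minimizer. Let $P=(r_0,z_0)$ and $4\rho\le r_0$, and let $D_{2\rho}(P)$ lie in the domain of $u$. There are absolute constants $C,c_0>0$ such that the following hold.
\begin{itemize}
\item[(i)] In $\{r>0\}$, $u$ is locally Lipschitz, and it is harmonic where it is positive. If $u(P)=0$, then $u\le C\rho\sqrt{|z_0|+\rho}/r_0$ in $D_\rho(P)$.
\item[(ii)] If $2\rho\le z_0$ and $u\le c_0\rho\sqrt{z_0}/r_0$ in $D_\rho(P)$, then $u(P)=0$.
\item[(iii)] In $\{r>0,z>0\}$, the set $\p\{u>0\}$ is locally a smooth curve. The function $u$ is smooth up to it from the positive side, and $r|\nabla u|=\ell\sqrt z$ on it.
\item[(iv)] A locally bounded sequence of local minimizers has a subsequence converging to a local minimizer. The convergence is weak in $H^1_{loc}$, strong in $L^2_{loc}$, and locally uniform in $\{r>0\}$. In $\{r>0,z>0\}$ the free boundaries converge in $C^1_{loc}$, and the gradients converge locally uniformly up to them.
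\end{itemize}
The analogues of (iii) and (iv) hold for functionals \eqref{planar} whose coefficients converge smoothly to positive constants.
\end{lemma}

The minimality of the limit in (iv) also holds across the axis. To see this, let $v$ be a competitor for the limit $u$, and test $u_j$ with $v+(1-\eta)(u_j-u)$ for a cut-off $\eta$. This standard argument uses only the local integrability of the weight.

\subsection{The conical flow}
Let $\omega\in[0,\pi]$ be the angle between $X$ and the negative $z$-axis. A function $|X|^{1/2}g(\omega)$ which is harmonic near that half-axis is determined up to a factor. For $\ell=1$ we have $g=\sin(3\omega/2)/\sin\omega$, and for $\ell=2$ we have $g=P'_{3/2}(\cos\omega)$, see \cite{G2,VW2}. The first zero of $g$ is $\pi-\beta_\ell>\pi/2$. We define
$$
G=c_\ell|X|^{1/2}g(\omega)\ \text{ for }\omega<\pi-\beta_\ell,\qquad G=0\ \text{ elsewhere}.
$$
Here $c_\ell>0$ is the unique constant for which $r|\nabla G|=\ell\sqrt z$ on the cone $\omega=\pi-\beta_\ell$.

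\section{Variational construction of the bubbles}\label{s3}

\subsection{Variational setup}
We call $u$ a \emph{monotone minimizer} with Froude number $F$ if it has the following properties. It is a local minimizer in $\cC$, it satisfies $0\le u\le F$ and $u_r\ge0\ge u_z$, its trace on $\p\cC$ is $F$, and
\begin{equation}\label{cacc}
\int_\cC\eta^2|\nabla u|^2\le4F^2\int_\cC|\nabla\eta|^2+\ell^2\int_{\{\eta\neq0\}}\frac{z_+}{r^2}
\end{equation}
for all Lipschitz $\eta(r,z)\in[0,1]$ with compact support in $\overline\cC$.

\begin{proposition}\label{p1}
For every $F>0$ there is a monotone minimizer. If $F_j\to F>0$, then any sequence of monotone minimizers with Froude numbers $F_j$ has a subsequence converging, as in Lemma \ref{std}(iv), to one with Froude number $F$.
\end{proposition}

\begin{proof}
Minimize $J(v;\cC\cap\{|z|<N\})$ among the functions $v(r,z)$ with $v=F$ on $r=1$. No condition is imposed at $z=\pm N$. The direct method gives a minimizer, and by truncation we may assume $0\le v\le F$.

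For each $z$, replace $F-v$ by its symmetric decreasing rearrangement in $x$. This does not increase the Dirichlet integral \cite{Ka}. It turns $\{v(\cdot,z)=0\}$ into a centered ball of the same measure. Since $r^{-2}$ is decreasing, the second term of $J$ does not increase either.

Next, for each $x$, replace $v$ by its nonincreasing rearrangement in $z\in(-N,N)$. Again the Dirichlet integral does not increase \cite{Ka}. The second term does not increase because $z_+$ is nondecreasing. This operation preserves order, so it preserves the boundary value and the monotonicity in $r$.

We obtain a minimizer $u_N$ which is monotone in both variables. Convexity gives
$$
\big|\nabla\big(u_N+\eta^2(F-u_N)\big)\big|^2\le(1-\eta^2)|\nabla u_N|^2+4F^2|\nabla\eta|^2 .
$$
Comparing $u_N$ with $u_N+\eta^2(F-u_N)$ therefore yields \eqref{cacc}. This bound holds up to the wall, so it is preserved under weak limits, and so is the trace. Both claims now follow from Lemma \ref{std}(iv).
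\end{proof}

For the rest of this section, $u$ is a monotone minimizer. Monotonicity turns integral bounds into pointwise ones. Indeed, for $c,\rho>0$,
\begin{equation}\label{box}
u(r,z)\ \ge\ \text{the mean of $u$ over }\{r'<c\rho,\ z<z'<z+\rho\}\qquad\text{if } r\ge c\rho .
\end{equation}

\subsection{The free surface and the film}
Put $R(z)=\sup\{r>0:u(r,z)=0\}$, with $R(z)=0$ if this set is empty.

\begin{proposition}\label{p2}
The function $R$ is continuous and $R<1$. It vanishes exactly on a half-line $(-\infty,z_*]$ with $0\le z_*<\infty$, and it is strictly increasing on $[z_*,\infty)$. The function $u$ solves \eqref{20}, is smooth up to $\Gamma$ and $\p\cC$, and satisfies \eqref{asym}.
\end{proposition}

\begin{proof}
The function $R$ is nondecreasing and upper semicontinuous. If $R(z_1)=1$, then $u=0$ for $z\ge z_1$, which contradicts the boundary value. Hence $R<1$, and $u$ is positive, harmonic and smooth near each point of the wall.

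In $\{z<0\}$, $u$ is positive and harmonic. If $u(r_0,0)=0$ with $r_0>0$, then Lemma \ref{std}(i) gives $u=O(\rho^{3/2})$ at distance $\rho$ from that point. This contradicts Hopf's lemma. So $R=0$ on $(-\infty,0]$.

Since $u\le F$, Lemma \ref{std}(ii) with $P=(1-2\rho,z)$ and $\rho=F/(c_0\sqrt z)$ shows that
\begin{equation}\label{thin}
1-R(z)\le CF/\sqrt z\qquad\text{for large } z.
\end{equation}
Thus $z_*=\sup\{z:R(z)=0\}$ is finite.

A jump of $R$ would give a horizontal piece of free boundary at some level $z_1>0$. On it $u_r=0$ and $u_z=-\ell\sqrt{z_1}/r$, so $u_{rz}>0$. Then $u_r<0$ at nearby points with $z<z_1$, which is false. Similarly, on a vertical piece $r=r_1>0$ we would have $u_z=0$ and $u_r=\ell\sqrt z/r_1$. Then $u_z>0$ at nearby points with $r>r_1$, which is again false. Hence $R$ is continuous, and it is strictly increasing on $[z_*,\infty)$. By Lemma \ref{std} and the removability of the axis, $u$ solves \eqref{20}.

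To prove \eqref{asym}, let $z_j\to\infty$ and put
$$
u_j(\xi,\zeta)=u\big(1-\xi/\sqrt{z_j},\ z_j+\zeta/\sqrt{z_j}\big).
$$
By \eqref{cacc} and Lemma \ref{std}(iv), a subsequence converges to a local minimizer $u_\infty$ of $\int|\nabla v|^2+\ell^2\mathbf 1_{\{v>0\}}$ in $\{\xi>0\}$, with trace $F$. This limit is nonincreasing in $\xi$ and in $\zeta$. By \eqref{thin} it vanishes for $\xi\ge CF$.

The limits of $u_\infty$ as $\zeta\to\pm\infty$ are local minimizers with the same properties, and they depend only on $\xi$. By the free boundary condition, both equal $(F-\ell\xi)_+$. Monotonicity in $\zeta$ gives $u_\infty=(F-\ell\xi)_+$. The convergence is in $C^1$ up to the free boundary by Lemma \ref{std}(iv), and up to the wall by Schauder estimates. This is \eqref{asym}.
\end{proof}

\subsection{The tip}
Lemma \ref{std} gives no information on the axis. The next lemma shows that a fast flow cannot contain a thin spike of gas there.

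\begin{lemma}\label{spike}
For every $\theta>1$ there is $c=c(\theta)\in(0,1)$ with the following property. Let $X_1=(0,z_1)$ with $z_1\ge0$, and let $0<\rho<1$. If
$$
u\ge\theta\sqrt{z_1+\rho}\qquad\text{on }\p B_\rho(X_1)\cap\{r\ge c\rho\},
$$
then $R(z_1)=0$.
\end{lemma}

\begin{proof}
Write $Y=(X-X_1)/\rho$, $s=r/\rho$ and $\la=\sqrt{z_1+\rho}$. Choose $b\in(1,\theta)$ and $\mu\in(0,\ell)$ with $\mu b>\ell$. For $\eps\ge0$, $|Y|\le1$ and $s>0$, set
$$
v_\eps=b+A\delta|Y|-\big(\eps+\delta|Y|^{\mu+1}\big)s^{-\mu}.
$$
In the variable $Y$ we have $\Delta s^{-\mu}=-\mu(\ell-\mu)s^{-\mu-2}<0$. With $t=|Y|/s\ge1$, we also have
$$
\Delta\big(|Y|^{\mu+1}s^{-\mu}\big)=\frac{t^\mu}{|Y|}\Big[(\mu+1)(n-1-\mu)-\mu(\ell-\mu)t^2\Big]\le\frac{C_\mu}{|Y|}.
$$
Since $\Delta|Y|=(n-1)/|Y|$, we can fix $A\ge1$ so that $\Delta v_\eps>0$ for all $\delta>0$.

At a zero of $v_\eps$ we have, because $\mu<2$,
$$
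s\,\p_sv_\eps\ge\mu\big(\eps+\delta|Y|^{\mu+1}\big)s^{-\mu}-(\mu+1)\delta|Y|^{\mu-1}s^{2-\mu}\ge\mu b-3\delta .
$$
Fix $\delta\in(0,1)$ so small that $b+A\delta<\theta$ and $\mu b-3\delta>\ell$. Put $c=(\delta/\theta)^{1/\mu}$. On $|Y|=1$ we have $v_\eps<0$ if $s<c$, and $v_\eps<\theta$ if $s\ge c$. So $\la v_\eps<u$ on $|Y|=1$.

For large $\eps$, we have $\la v_\eps<0\le u$ in the whole ball. For each $\eps>0$, $v_\eps\to-\infty$ at the axis. Now decrease $\eps$, and suppose that $\la v_\eps$ first touches $u$ at some $\eps>0$. The contact point is interior and lies off the axis.

At that point $u$ cannot be positive, because $\Delta v_\eps>0$. So $u=v_\eps=0$ there. Since $\p_sv_\eps>0$, the point lies on $\Gamma$, and
$$
\ell\sqrt z=r|\nabla u|\ge\la\,s\,\p_sv_\eps>\ell\la .
$$
This is impossible, as $z\le z_1+\rho=\la^2$. Hence $u\ge\la v_0$. On $z=z_1$ we have $v_0=b+(A-1)\delta s>0$, so $R(z_1)=0$.
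\end{proof}

\begin{proposition}\label{p3}
Condition \eqref{tip} holds. If $z_*>0$, then $R(z)=o(z-z_*)$ as $z\downarrow z_*$.
\end{proposition}

\begin{proof}
Let $X_*=(0,z_*)$ and $q=\lim_{\rho\to0}\operatorname{ess\,sup}_{B_\rho(X_*)}u$. Since $u$ is subharmonic, its mean over $B_\rho(X_*)$ is at least $q$. Therefore
\begin{equation}\label{L1}
u(X_*+\rho\,\cdot)\to q\quad\text{in }L^1_{loc}\quad\text{as }\rho\to0.
\end{equation}
As $u$ is harmonic in $\{z<z_*\}$, it follows that $u(0,z)\to q$ as $z\uparrow z_*$.

Suppose that $q>\sqrt{z_*}$, and choose $\theta>1$ with $\theta\sqrt{z_*}<q$. By \eqref{L1} and \eqref{box}, the hypothesis of Lemma \ref{spike} holds with $z_1=z_*+\rho$ when $\rho$ is small. Then $R(z_*+\rho)=0$, a contradiction. So $q\le\sqrt{z_*}$.

For the reverse inequality, it suffices to show that $u(0,z_1)^2\ge z_1$ for $0<z_1<z_*$. Let $S$ be the area of the unit sphere in $\R^{\ell+2}$. The function $\min\{1,|y|^{-\ell}\}$ has Dirichlet integral $\ell S$ on $\R^{\ell+2}$. So, given $\gamma>0$, there is a compactly supported radial Lipschitz function $\phi\in[0,1]$ with $\phi=1$ on $|y|\le1$ and $\int|\nabla\phi|^2\le(1+\gamma)\ell S$. Put
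$$
f(y,\zeta)=\phi(y)\min\{1,(L+1-|\zeta|)_+\},\qquad f_\eps(X)=f\Big(\frac x\eps,\frac{z-z_1}\eps\Big).
$$
Compare $u$ with $u(1-f_\eps)$. Since $u$ is positive and harmonic near $(0,z_1)$,
$$
0\le\int|\nabla(uf_\eps)|^2-\int_{\{r<\eps,\ |z-z_1|<L\eps\}}\frac{\ell^2z}{r^2}.
$$
Dividing by $\eps^{n-2}$ and letting $\eps\to0$, we get
$$
u(0,z_1)^2\big(2L(1+\gamma)\ell S+C_\gamma\big)\ge2L\ell S\,z_1 .
$$
Let $L\to\infty$ and then $\gamma\to0$. This proves \eqref{tip}.

Finally, let $z_*>0$, so that $q>0$. For any $c>0$, \eqref{L1} and \eqref{box} give $u(c\rho,z_*+\rho)>0$ for small $\rho$. That is, $R(z_*+\rho)<c\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take the monotone minimizer of Proposition \ref{p1}. By Propositions \ref{p2} and \ref{p3}, it is a bubble with the stated properties.
\end{proof}

\section{Uniqueness of bubbles}\label{s4}

Let $(R_i,u_i)$ be arbitrary bubbles, with tips $z_{*i}$ and Froude numbers $F_1\le F_2$. For $t>0$, put
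$$
v=u_1/F_1,\qquad v^t(r,z)=u_2(r,z-t)/F_2 .
$$
Both functions equal $1$ on the wall. On the free surface of $v^t$,
\begin{equation}\label{strict}
r|\nabla v^t|=\ell\sqrt{z-t}/F_2<\ell\sqrt z/F_1 .
\end{equation}

Since $r\p_ru_1=\ell(w_1-u_1)$, condition \eqref{film} lets us fix $z_0>z_{*1}$ such that $rv_r\ge v$ in $\Omega_1\cap\{z\ge z_0\}$. Thus
\begin{equation}\label{vr}
r\mapsto v(r,z)/r\ \text{ is nondecreasing for } z\ge z_0 .
\end{equation}

The two films merge at infinity, so contact there must be excluded. We do this with the scaling symmetry of the problem.

\begin{lemma}\label{tail}
Let $t>0$. If $v\le v^t$ on $\{z=z_0\}$, then $v\le v^t$ on $\{z\ge z_0\}$.
\end{lemma}

\begin{proof}
For $\la>1$ and $z\ge z_0$, put $z'=z_0+(z-z_0)/\la$ and
$$
V_\la(r,z)=\la^{1/2}v(r/\la,z'),\qquad K_\la=\{z\ge z_0,\ \la R_1(z')\le r\le1\}.
$$
The function $V_\la$ vanishes outside $K_\la$ and is harmonic where it is positive. On its free surface,
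\begin{equation}\label{sub}
r|\nabla V_\la|=\ell\sqrt{\la z'}/F_1\ge\ell\sqrt z/F_1 .
\end{equation}
Since $R_1\to1$, the set $K_\la$ is compact. It is empty for large $\la$.

By \eqref{vr}, $V_\la(r,z)\le\la^{-1/2}v(r,z')$. It follows that $V_\la<v^t$ at the points of $K_\la$ with $r=1$. The same holds at the points of $K_\la$ with $z=z_0$, because $v>0$ there.

Suppose that $V_\la\ge v^t$ at some point of $K_\la$, for some $\la>1$. By compactness there is a largest such $\la$. For this $\la$ we have $V_\la\le v^t$ everywhere, with equality at a point $P\in K_\la$ where $r<1$ and $z>z_0$.

If $V_\la(P)>0$, then $V_\la=v^t$ on a component of $\{V_\la>0\}$. This is impossible, since every such component reaches the wall. If $V_\la(P)=0$, then $P$ lies on both free surfaces and $|\nabla V_\la|\le|\nabla v^t|$ at $P$. This contradicts \eqref{strict} and \eqref{sub}.

Hence $V_\la\le v^t$ for all $\la>1$. Letting $\la\downarrow1$ gives the claim.
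\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $I$ be the set of $t>0$ such that $v\le v^t$ on $\{z\le z_0\}$. It is closed in $(0,\infty)$. By the maximum principle in $\Omega_1\cap\{z<z_0\}$, we have $t\in I$ as soon as
\begin{equation}\label{crit}
R_2(z-t)\le R_1(z)\ \text{ for } z\le z_0,\qquad\text{and}\qquad v\le v^t\ \text{ on }\{z=z_0\}.
\end{equation}
Hopf's lemma gives $1-v(r,z_0)\ge c(1-r)$. Together with \eqref{up}, this shows that \eqref{crit} holds for all large $t$.

Let $\tau=\inf\{t>0:[t,\infty)\subset I\}$, and suppose that $\tau>0$. Then $\tau\in I$, and Lemma \ref{tail} gives $v\le v^\tau$ everywhere. In particular, $R_2(z-\tau)\le R_1(z)$ for all $z$.

At a common point of the two free surfaces we would have $|\nabla v|\le|\nabla v^\tau|$, contrary to \eqref{strict}. If the two tips coincided, that is $z_{*1}=z_{*2}+\tau$, then \eqref{tip} would give
$$\sqrt{z_{*1}}/F_1\le\sqrt{z_{*2}}/F_2.$$
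This is false, because $z_{*1}>z_{*2}$ and $F_1\le F_2$. Therefore
$$
z_{*2}+\tau>z_{*1},\qquad R_2(z-\tau)<R_1(z)\ \text{ for } z>z_{*1}.
$$
The strong maximum principle and Hopf's lemma now give
$$
v^\tau(r,z_0)-v(r,z_0)\ge c(1-r),\qquad R_1(z_0)\le r\le1 .
$$
By compactness, and because $u_2$ is $C^1$ up to the wall, \eqref{crit} holds for all $t$ near $\tau$. This contradicts the definition of $\tau$.

Thus $I=(0,\infty)$. By Lemma \ref{tail}, $v\le v^t$ everywhere for all $t>0$. Letting $t\to0$ gives \eqref{order}.
\end{proof}

\section{Continuation in the Froude number}\label{s5}

By Theorem \ref{t2}, the bubble $u=u_F$ is the monotone minimizer. By Proposition \ref{p1} and uniqueness, $F\mapsto u_F$ is continuous into $L^2_{loc}$. Put
$$
M(\rho)=\operatorname*{ess\,sup}_{B_\rho}u .
$$
The first two lemmas compare $M(\rho)$ with $\sqrt\rho$ at a single scale. Their constants do not depend on $F$.

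\begin{lemma}\label{growth}
There is $C_0$ such that, if $z_*=0$, then $M(\rho)\le C_0\sqrt\rho$ for all $\rho\le1/10$.
\end{lemma}

\begin{proof}
Let $h$ be the harmonic function in $B_{8\rho}$ with the boundary values of $u$. Then $h\ge u$, so Harnack's inequality gives $h\ge c_1M(\rho)$ in $B_{4\rho}$. By minimality and Poincar\'e's inequality,
$$
\int_{B_{8\rho}}|h-u|^2\le C\rho^2\int_{B_{8\rho}}|\nabla(h-u)|^2\le C\rho^2\int_{B_{8\rho}}\frac{z_+}{r^2}\le C\rho^{n+1}.
$$
Let $c=c(2)$ be the constant of Lemma \ref{spike}, and let $X_1=(0,\rho)$. By \eqref{box},
$$
u\ge c_1M(\rho)-C\sqrt\rho\qquad\text{on }\p B_\rho(X_1)\cap\{r\ge c\rho\}.
$$
Since $R(\rho)>0$, Lemma \ref{spike} forces $c_1M(\rho)-C\sqrt\rho<2\sqrt{2\rho}$.
\end{proof}

\begin{lemma}\label{round}
There is $\eps_0>0$ with the following property. If $M(\rho_0)\le\eps_0\sqrt{\rho_0}$ for some $\rho_0\le1/2$, then $z_*=0$ and there is $\kappa>0$ such that
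\begin{equation}\label{nose}
u(X)=\kappa z_-+o(|X|)\ \text{ as } X\to0,\qquad Z(r)=(\kappa r/\ell)^2+o(r^2)\ \text{ as } r\to0,
\end{equation}
where $z_-=\max\{-z,0\}$.
\end{lemma}

\begin{proof}
Suppose that $R(z_1)\ge\rho$. Then the subharmonic function $u$ vanishes on the flat part of the half-ball $B_\rho((0,z_1))\cap\{z<z_1\}$. Comparison with a harmonic function gives
\begin{equation}\label{half}
u\le C\,\frac{z_1-z}{\rho}\,M(z_1+\rho)\qquad\text{in }B_{\rho/2}((0,z_1))\cap\{z<z_1\}.
\end{equation}

\emph{Step 1: decay.} Let $\sigma>0$ be small and put $\eps_0=c_0\sigma^{3/2}$. Assume that $M(\rho)\le\eps_0\sqrt\rho$. Lemma \ref{std}(ii), applied in the disc $D_{\sigma\rho/2}((\rho/2,\sigma\rho))$, gives $R(\sigma\rho)\ge\rho/2$. Then \eqref{half} gives
$$
M(\sigma\rho)\le C\sigma M(\rho)\le\sigma^{3/4}M(\rho),
$$
once $\sigma$ is fixed small enough. So the assumption also holds at scale $\sigma\rho$. Iterating from $\rho_0$, we obtain $z_*=0$ and, for small $\rho$,
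$$
M(\rho)\le C\rho^{3/4},\qquad Z(\rho)\le2\rho .
$$
From here on, constants may depend on $\rho_0$.

\emph{Step 2: flatness.} In $\{r>0\}$, the measure $\Delta u$ is surface measure on $\Gamma$ with density $\ell\sqrt z/r$. Since $u$ is nonnegative and subharmonic, the mass of $\Delta u$ in $B_{5\rho}$ is at most $C\rho^{n-2}M(10\rho)$. The part of $\Gamma$ with $\rho<r<2\rho$ lies in $B_{5\rho}$ and has area at least $c\rho^{n-1}$. The density there is at least $\ell\sqrt{Z(\rho)}/(2\rho)$. Hence
\begin{equation}\label{flux}
\sqrt{Z(\rho)}\le CM(10\rho),
\end{equation}
and so $Z(r)\le Cr^{3/2}$. Now \eqref{half}, with $\rho=4r$ and $z_1=Z(4r)$, gives $u(r,0)\le Cr^{5/4}$.

\emph{Step 3: the expansions.} In $\{z<0\}$, the function $u$ is harmonic and its boundary values are $O(r^{5/4})$. The Poisson formula therefore gives
$$u=\kappa|z|+O(|X|^{5/4})\quad\text{in }\{z\le0\}.$$
Hopf's lemma gives $\kappa>0$. For $z>0$ we have $0\le u(r,z)\le u(r,0)$. This proves the first part of \eqref{nose}.

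By \eqref{flux}, the nondecreasing functions $g_\rho(r)=\sqrt{Z(\rho r)}/\rho$ are now locally bounded as $\rho\to0$. The free surface of $u(\rho\,\cdot)/\rho$ is the monotone curve $z=\rho g_\rho(r)^2$. Its arclength element thus differs from $dr$ by a measure whose mass tends to zero on bounded intervals. The density of the Laplacian of $u(\rho\,\cdot)/\rho$ on this curve is $\ell g_\rho(r)/r$.

These Laplacians converge to $\Delta(\kappa z_-)$, which has density $\kappa$ on $\{z=0\}$. Hence $g_\rho\to\kappa r/\ell$ in distributions on $(0,\infty)$. By monotonicity the convergence is pointwise. Taking $r=1$ gives the second part of \eqref{nose}.
\end{proof}

\begin{lemma}\label{dich}
Let $z_*=0$, and put $u^\rho(X)=u(\rho X)/\sqrt\rho$. Then either \eqref{nose} holds, or
\begin{equation}\label{cone}
u^\rho\to G\ \text{ as }\rho\to0,\qquad R(z)/z\to\tan\beta_\ell\ \text{ as } z\downarrow0 .
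\end{equation}
\end{lemma}

\begin{proof}
The functions $u^\rho$ are local minimizers. By Lemma \ref{growth} they are locally bounded, uniformly in $\rho$. Following \cite{W}, put
$$
W(\rho)=J(u^\rho;B_1)-\frac12\int_{\p B_1}(u^\rho)^2 .
$$
Let $H^\rho$ be the extension of $u^\rho|_{\p B_1}$ which is homogeneous of degree $1/2$. We have $J(u^\rho;B_1)=\rho^{1-n}J(u;B_\rho)$, and differentiation gives, for almost every $\rho$,
$$
\rho W'(\rho)=(n-1)\big(J(H^\rho;B_1)-J(u^\rho;B_1)\big)+\int_{\p B_1}\Big(X\cdot\nabla u^\rho-\frac12u^\rho\Big)^2 .
$$
The first term on the right is nonnegative by minimality, and $W$ is bounded below. So the last term is integrable with respect to $d\rho/\rho$ near $\rho=0$. It follows that every subsequential limit $u^0$ of $u^\rho$ is a local minimizer which is homogeneous of degree $1/2$.

Suppose that some limit $u^0$ vanishes identically. The mean value inequality then gives $M(\rho_j)=o(\sqrt{\rho_j})$ along a sequence, and Lemma \ref{round} gives \eqref{nose}.

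Suppose now that $u^0\not\equiv0$. Since $u^0_z\le0$, its positivity set in $\{r>0\}$ is a cone $\{\omega<\omega_0\}$. If $\omega_0=\pi$, then $u^0$ is harmonic in $\R^n$, which is impossible for degree $1/2$. So $\omega_0<\pi$, and $u^0$ is a multiple of $G$. By Lemma \ref{std}(iii), $u^0=G$.

Thus, if \eqref{nose} fails, every limit equals $G$. The convergence of the free boundaries in Lemma \ref{std}(iv) then gives \eqref{cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\mathcal R$ be the set of $F$ for which $z_*=0$ and \eqref{nose} holds. Let $\mathcal P$ be the set for which $z_*=0$ and \eqref{cone} holds. Let $\mathcal K$ be the set for which $z_*>0$. By Lemma \ref{dich}, these three sets cover $(0,\infty)$. They are disjoint, since
\begin{equation}\label{ratio}
\lim_{\rho\to0}\frac{u_F(0,-\rho)}{G(0,-\rho)}=
\begin{cases}0,&F\in\mathcal R,\\ 1,&F\in\mathcal P,\\ \infty,&F\in\mathcal K.\end{cases}
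\end{equation}
In the last case we used that $u_F$ is positive and harmonic near the origin.

\emph{The set $\mathcal R$ is nonempty and open.} Since $u_F\le F$, Lemma \ref{round} with $\rho_0=1/2$ shows that $\mathcal R$ contains all small $F$. Now let $F\in\mathcal R$. By \eqref{nose}, we can fix $\rho\le1/4$ such that the mean of $u_F$ over $B_{2\rho}$ is less than $2^{-n}\eps_0\sqrt\rho$. The same is true for $u_{F'}$ when $F'$ is near $F$. The mean value inequality gives $u_{F'}\le\eps_0\sqrt\rho$ in $B_\rho$. By Lemma \ref{round}, $F'\in\mathcal R$.

\emph{The set $\mathcal K$ is nonempty and open.} By Lemma \ref{growth} and \eqref{ratio}, $F\notin\mathcal K$ if and only if
$$
u_F(X)\le C_0|X|^{1/2}\quad\text{almost everywhere in }B_{1/10}.
$$
This condition is closed in $F$. To see that it fails for large $F$, let $h$ be the bounded harmonic function in $\cC\cap\{z<0\}$ which equals $1$ on the wall and $0$ on $\{z=0\}$. Then $u_F\ge Fh$, and $h(0,-1/20)>0$.

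Since $(0,\infty)$ is connected, there is some $F_c\in\mathcal P$. By \eqref{order}, the limit in \eqref{ratio} is at most $F/F_c<1$ when $F<F_c$, and at least $F/F_c>1$ when $F>F_c$. Therefore
$$
\mathcal R=(0,F_c),\qquad\mathcal P=\{F_c\},\qquad\mathcal K=(F_c,\infty).
$$
The shapes in (a), (b) and (c) are given by \eqref{nose}, \eqref{cone} and Proposition \ref{p3}.

It remains to check the monotonicity statements. By \eqref{order} and \eqref{nose}, $\kappa(F)/F$ is nondecreasing, so $\kappa$ is strictly increasing. By \eqref{order}, $z_*$ is nondecreasing. If two values $F_1<F_2$ in $\mathcal K$ had the same $z_*$, then \eqref{order} and \eqref{tip} would give $\sqrt{z_*}/F_1\le\sqrt{z_*}/F_2$, which is false. This finishes the proof.
\end{proof}

\end{document}
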